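\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\poly}{N^{O(1)}}

\title{The homeomorphism problem for hyperbolic $3$-manifolds is in PSPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

We prove that the homeomorphism problem for compact orientable hyperbolic $3$-manifolds, closed or with totally geodesic boundary, is solvable in polynomial space, and hence in time $2^{\poly}$ for triangulations with $N$ tetrahedra. The same holds for the equivalence problem for hyperbolic links. Under the generalized Riemann hypothesis all three problems belong to the class $\Sigma_2^p$ of the polynomial hierarchy. The reason is that every isomorphism between the relevant groups has, up to conjugation, a description of polynomial size.

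For the manifolds constructed in \cite{FMS21} the homeomorphism problem reduces to the isomorphism problem for framed graphs, because the given spine is the canonical one. For arbitrary triangulations of closed hyperbolic manifolds the problem is decidable \cite{Sel95, Man02}, and Kuperberg \cite{Kup19} showed that it is elementary recursive for all closed oriented $3$-manifolds. The best explicit time bound known to us for closed hyperbolic manifolds is $2^{2^{N^{O(N)}}}$, due to Scull \cite{Scu21}. We do not obtain membership in NP, and we do not treat non-hyperbolic manifolds or general cusped ones.

Several ideas come from earlier work. Real algebraic geometry is used to bound the holonomy in \cite{Scu21}. The bound in Lemma~2 goes back to White \cite{Whi01}, and our proof is close to an argument of Agol and Liu \cite{AL12}. Lemma~4 is inspired by the orbit counting algorithm of \cite{AHT06}, Lemma~5 by Stallings foldings \cite{Sta83}, and Lemma~6 by the compression of solutions of word equations \cite{PR98}.

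A \emph{program} (straight-line program) over a set $X$ is a finite sequence of words in $X^{\pm1}$, called \emph{lines}. Each line is empty, or a letter, or the inverse of an earlier line, or the product of two earlier lines. The \emph{size} of a program is the number of lines, and its \emph{depth} is the length of the longest chain of references. If $X$ lies in a group, the program \emph{computes} the elements represented by its lines. We will extend programs in three ways.
\begin{itemize}
\item A product of $k$ lines adds $O(k)$ to the size and $O(\log k)$ to the depth.
\item An $n$th power of a line adds $O(\log n)$ to both.
\item A subword of a line in a program of depth $h$ is a product of $O(h)$ lines and their inverses (follow the references towards the two ends of the subword). So it adds $O(h)$ to the size and $O(\log h)$ to the depth.
\end{itemize}
All implied constants in this paper are absolute.

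Let $M=\HH^3/\Gamma$ be a closed orientable hyperbolic manifold. A \emph{marked triangulation} of $M$ is a simplicial triangulation $T$ together with a simplicial automorphism $t$ of order at most $7$ that is an isometry of $M$ and fixes a vertex $v_0$. The case $t=1$ is allowed, and is all that is needed for closed manifolds. Let $T$ have at most $N$ tetrahedra, and let $\tilde T$ be its lift to $\HH^3$. Choose a maximal tree in $T$ and a lift $T_0\subset\tilde T$ of it, containing a lift $\tilde v_0$ of $v_0$. The oriented edges of $T$ determine a symmetric generating set $S$ of $\Gamma$, with one relation for each triangle and with the edges of the tree representing~$1$. We also write $t$ for the lift of $t$ that fixes $\tilde v_0$, and put $G=\Gamma\rtimes\langle t\rangle\subset O(3,1)$. A presentation of $G$ with the \emph{standard generators} $S\cup\{t\}$ can be read off from $(T,t)$ in polynomial time. For $g\in\Gamma$ we denote by $\|g\|$ the least size of a program over $S$ that computes~$g$.

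\begin{lemma}
There is a $G$-equivariant map $\tilde f\colon\tilde T\to\HH^3$ such that
\begin{enumerate}
\item on each simplex, $\tilde f$ is a normalized linear map to the hyperboloid model;
\item the image of each edge has length at most $L=2^{O(N)}$;
\item $\sum_{w}\exp_{\tilde f(v)}^{-1}\tilde f(w)=0$ for each vertex $v$, where $w$ runs over the neighbours of~$v$.
\end{enumerate}
\end{lemma}
\begin{proof}
The homomorphisms $\Gamma\to O(3,1)$ form a real algebraic set given by $O(N)$ quadratic equations with bounded integer coefficients in $O(N)$ variables. Each connected component of such a set contains a point of norm at most $2^{2^{O(N)}}$ \cite{BR10}. The orbit of the holonomy under conjugation by the identity component of $O(3,1)$ is open by local rigidity \cite{Wei62}, and closed because $\Gamma$ is non-elementary. So it is a component. Therefore some point of $\HH^3$ is moved by at most $2^{O(N)}$ by every element of~$S$.

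The $\Gamma$-equivariant maps from the vertices of $\tilde T$ to $\HH^3$ form a finite product of copies of $\HH^3$. The \emph{energy} of such a map is the sum, over the edges of $T$, of the squared distances between the images of the endpoints. It is a smooth, convex and proper function. Its minimizers form a compact convex set on which $t$ acts by isometries, so one of them is $G$-equivariant. Extend it to the simplices as in~(1). Comparison with the map sending $T_0$ to the point found above gives~(2), and the vanishing of the gradient gives~(3).
\end{proof}

Put $o=\tilde f(\tilde v_0)$, so that $to=o$. The induced map $f\colon M\to M$ is homotopic to the identity. In particular it has degree one, and $\tilde f$ is onto. Let $\varepsilon$ be the minimum of $1$ and the length of the shortest closed geodesic in~$M$.

\begin{lemma}
We have $\varepsilon\ge2^{-O(N)}$.
\end{lemma}
\begin{proof}
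We may assume that $\varepsilon$ is small. Then the shortest geodesic has an embedded open tube $V$ of radius $R\ge\frac12\log(1/\varepsilon)-O(1)$ \cite{Mey87}. In cylindrical coordinates, the integral generator of $H^2_c(V)$ is represented by a closed form $\omega=\beta(r)\sinh r\,dr\wedge d\varphi$, where $\beta$ is supported in $(R-1,R)$ and $|\omega|=|\beta|=O(e^{-R})$.

Let $U=f^{-1}(V)$. The lifts of $V$ are disjoint and convex, so $U$ meets each open simplex of $T$ in finitely many open convex sets, which we call \emph{pieces}. The pieces are the cells of the quotient $M/(M\setminus U)$, apart from the base point. Integrating $f^*\omega$ over the $2$-pieces gives a cellular cocycle $u$. It takes integer values on integer cycles. It does not vanish on all of them, because $f\colon U\to V$ is proper of degree one and hence injective on $H^2_c(V;\mathbb R)$. A hyperbolic triangle has area less than $\pi$, so
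$$\sum_P|u(P)|=O(Ne^{-R}),$$
where $P$ runs over the $2$-pieces. It is therefore enough to show that the space of $2$-cycles is spanned by integer cycles with coefficients $2^{O(N)}$.

The boundary of a $2$-piece contains at most three $1$-pieces. Call it \emph{special} if there are three. No line meets all three open sides of a triangle, so each triangle contains at most one special piece, and there are $k\le2N$ of them in total. Form a graph whose vertices are the $1$-pieces and whose edges are the $2$-pieces with two $1$-pieces in the boundary. Choose a spanning forest and a root in each of its trees. To each $2$-piece $P$ outside the forest add a chain in the forest, with coefficients of absolute value at most $3$, so that the boundary of the resulting chain $P'$ is supported on roots. Every cycle is a combination of the chains~$P'$.

The vector $\partial P'$ has $\ell^1$-norm at most $3$, and it is a multiple of one root unless $P$ is special. Hence a minimal linear dependence among these vectors either has at most two terms, or involves only the at most $3k$ roots coming from special pieces. In the second case it has at most $3k+1$ terms, and by Cramer's rule its coefficients can be taken to be integers of absolute value at most $3^{3k}$. The minimal dependences span all dependences, which completes the proof.
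\end{proof}

We now describe how the long edges of $\tilde f$ run along each other. Orient each edge of $T$, take its lift starting in $T_0$, and parametrize the image of this lift under $\tilde f$ by arc length. Let $I$ be the disjoint union of the parameter intervals, and let $x\colon I\to\HH^3$ be the parametrization. A point of an edge of $\tilde T$ is then given by a pair $(g,p)\in\Gamma\times I$, and its \emph{position} is $gx(p)$.

The inscribed circle of a triangle divides each side into two segments. (For a degenerate triangle, use Gromov products.) We call these points of division and the endpoints of the intervals \emph{cuts}. There are $\kappa=O(N)$ cuts in $I$. The \emph{clearance} $\cl(p)$ is the distance from $p$ to the nearest cut in its interval. The two segments at a corner of a triangle have equal length. The isometry between them that matches their ends at the corner, taken in either direction, is called a \emph{move}. A move $p\mapsto p'$ lifts to $\tilde T$ as $(g,p)\mapsto(gs,p')$, where $s\in S$ is the \emph{label} of the move. Two points at distance $a$ from the vertex of an angle $\alpha$, on its two sides, are at a distance $d$ with $\sinh(d/2)=\sinh a\sin(\alpha/2)$. The inscribed circle has diameter at most $\log3$. It follows that
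\begin{equation}\label{move}
\text{a move applied at $p$ changes the position by at most $2e^{-\cl(p)}$.}
\end{equation}

An \emph{itinerary} is a word in the moves. It is \emph{$r$-safe} at $p$ if its moves can be applied successively starting from $p$, and each of them is applied at a point of clearance at least $r$. The domain of a move ends at cuts, so we have the following \emph{shift principle}. If an itinerary is $r$-safe at $p$ and $|p-q|<r$, then it is $(r-|p-q|)$-safe at $q$, and each point of its trajectory is shifted by $\pm(q-p)$.

Put $\theta=CN^2$ and $\eta=\varepsilon/(1000\kappa)$. All itineraries used below will have length $2^{O(N^2)}$, with an implied constant independent of $C$. By \eqref{move} and Lemma~2 we can fix the absolute constant $C$ so that any such itinerary, if it is $(\theta-1)$-safe, changes the position by at most~$\eta$.

\begin{lemma}
For each $p\in I$ there is an itinerary of length at most $Q=2^{O(N)}$ that is $\theta$-safe at $p$ and ends at a point of clearance less than~$\theta$.
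\end{lemma}
\begin{proof}
Distinct points of a $\Gamma$-orbit are at least $\varepsilon$ apart. So a ball of radius $\varepsilon/4$ meets the images of at most $Q=O(NL/\varepsilon)$ edges of $\tilde T$. Suppose the assertion fails for this $Q$. Then every trajectory of length at most $Q$ from $p$ stays in $\{\cl\ge\theta\}$.

We build a set $\mathcal C$ of edges of $\tilde T$ with one marked point on each, starting from $(1,p)$. Whenever a move takes a marked point to an edge not yet in $\mathcal C$, add this edge and mark the image point. The positions of the marked points stay within $\eta$ of $x(p)$, so the process stops with $|\mathcal C|\le Q$. By the shift principle, the itinerary leading to $e\in\mathcal C$ also carries the oriented segment $[p,p+1]$ to $e$, and changes the positions of its points by at most $\eta$. Use this segment to orient~$e$.

Consider a triangle of $\tilde T$ with a side $e\in\mathcal C$. The marked point lies in one of its corners, and the corresponding move leads to a second side $e'\in\mathcal C$. This move respects the chosen orientations, since both sides are nearly parallel to $[x(p),x(p+1)]$. The image of the third side is at distance at least $\theta$ from the position of the marked point, so that side is not in $\mathcal C$. Thus the oriented edges of $\mathcal C$ form a finitely supported $1$-cocycle. Since $H^1_c(\mathbb R^3)=0$, it is the coboundary of a finitely supported function $h$ on the vertices.

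Let $\xi$ be the Killing field of the translation along the line from $x(p)$ to $x(p+1)$. The scalar product of $\xi$ with the velocity of a geodesic is constant along the geodesic. For an oriented edge $e$ denote this constant by $\Phi(e)$, with $\tilde f(e)$ traversed in unit time. Then $\Phi(e)>0$ for all $e\in\mathcal C$. On the other hand, summation by parts and Lemma~1(3) give
$$\sum_{e\in\mathcal C}\Phi(e)=-\sum_v h(v)\Bigl\langle\xi(\tilde f(v)),\sum_w\exp_{\tilde f(v)}^{-1}\tilde f(w)\Bigr\rangle=0,$$
a contradiction.
\end{proof}

Put $r_j=2^j\theta$, and let $J=O(N)$ be the least positive integer with $r_J\ge L$. The itinerary of Lemma~3 may be exponentially long. The next lemma replaces it by one that has a short program.

\begin{lemma}
For each $p\in I$ there are $g\in\Gamma$ and $p'\in I$ such that $\|g\|\le\poly$, $\cl(p')\le3\theta$, and $d(x(p),gx(p'))\le1$.
\end{lemma}
\begin{proof}
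For $1\le j\le J$ choose a set $P_j\subset\{\cl\le3r_j\}$ of $O(\kappa)$ points such that every point of $\{\cl\le3r_j\}$ is within $r_j/2$ of $P_j$. By downward induction on $j$ we construct, for each $p\in P_j$, an itinerary $w_{j,p}$ that is $r_j$-safe at $p$ and ends in $\{\cl<r_j\}$. All of these will be lines of one program over the set of moves.

By the shift principle, for each $q$ with $\cl(q)\le3r_j$ some $w_{j,p}$ is $r_{j-1}$-safe at $q$ and ends in $\{\cl\le3r_{j-1}\}$. So once the levels above $j$ have been constructed, every $q\in I$ has an itinerary $W(q)$ that is a product of at most $J$ lines, is $r_j$-safe at $q$, and ends in $\{\cl\le3r_j\}$. For $j=J$ it is empty.

Fix $p\in P_j$ and write $r=r_j$. If $\cl(p)<r$, let $w_{j,p}$ be empty. Otherwise, truncating the itinerary of Lemma~3, we get an $(r-1)$-safe trajectory $p=q_0,\dots,q_m$, with moves $\mu_0,\dots,\mu_{m-1}$, such that $\cl(q_m)<r-1$. Let $W_0$ and $W_m$ be empty, let $W_i=W(q_i)$ for $0<i<m$, and let $p_i$ be the point to which $W_i$ takes $q_i$. Decrease $m$, if necessary, to the first index with $\cl(p_m)<r-1$. Then $\cl(p_i)\le3r$ for all $i$. For $i<m$ the itinerary
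$$\ell_i=W_i^{-1}\mu_iW_{i+1}$$
is $(r-1)$-safe at $p_i$ and leads to $p_{i+1}$. Lift everything to $\tilde T$ starting from $(1,p)$, and let $e_i$ be the edge containing the lift of $p_i$. The positions of all these lifts are within $\eta$ of~$x(p)$.

Next we erase loops from the sequence $e_0,\dots,e_m$. Put $i_0=0$. Given $i_a<m$, let $i$ be the last index below $m$ with $e_i=e_{i_a}$, and put $\ell'_a=\ell_i$ and $i_{a+1}=i+1$. We stop when $i_u=m$. The edges $e_{i_0},\dots,e_{i_{u-1}}$ are distinct, and $\ell'_a$ starts within $2\eta$ of $p_{i_a}$. Put $K=140\kappa$, so that $2K\eta<1$. By the shift principle, for $b\le\min(u,K)$ the itinerary $\ell'_0\cdots\ell'_{b-1}$ is $(r-2)$-safe at $p$. It leads to a point $z_b$ with $|z_b-p_{i_b}|<1$, whose lift lies on $e_{i_b}$.

If $u\le K$, then $\cl(z_u)<r$. In this case let $w_{j,p}$ be the shortest prefix of $\ell'_0\cdots\ell'_{u-1}$ that ends in $\{\cl<r\}$.

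Suppose that $u>K$. The set $\{\cl\le3r+1\}$ is covered by $70\kappa$ segments of length at most $r/10$. Hence there are $a<b\le K$ such that $z_a$ and $z_b$ lie in the same segment and $v=\ell'_a\cdots\ell'_{b-1}$ preserves the direction of $I$. Near $z_a$, the itinerary $v$ acts as the translation by $\tau=z_b-z_a$, and $|\tau|\le r/10$. The lifts of $z_a$ and $z_b$ lie on distinct translates of one edge, and their positions are within $2\eta$ of each other. Therefore $|\tau|\ge\varepsilon-2\eta\ge\varepsilon/2$. Put $n=\lceil2L/\varepsilon\rceil+1$ and follow
$$\ell'_0\cdots\ell'_{a-1}\,v^n$$
from $p$ until the trajectory first enters $\{\cl<r\}$. Before this happens, each passage of $v$ is $r$-safe. By the shift principle, $v$ can then be applied again, and it again translates by $\tau$. Since $n|\tau|>L$, the trajectory must enter $\{\cl<r\}$. Let $w_{j,p}$ be the corresponding prefix.

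In both cases $w_{j,p}$ is obtained by multiplying $O(KJ)$ earlier lines, inverses and moves, taking at most one power with exponent $2^{O(N)}$, and taking a prefix. So one level multiplies the maximal length of an itinerary by at most $2^{O(N)}$, which gives the promised bound $2^{O(N^2)}$. One level also adds $O(N)$ to the depth. There are $O(N^2)$ itineraries $w_{j,p}$, so the whole program has size~$\poly$.

After the last level, every $p\in I$ has a $\theta$-safe itinerary that is a product of at most $J$ lines and ends at a point $p'$ with $\cl(p')\le3\theta$. Replacing the moves by their labels gives a program for the required element~$g$.
\end{proof}

\begin{lemma}
We have $\diam M\le\poly$, and $\|g\|\le\poly\,(1+d(o,go))$ for all $g\in\Gamma$.
\end{lemma}
\begin{proof}
Fix $\rho\in(0,1)$ such that $2\rho$ is less than the Margulis constant. The set $x(\{\cl\le3\theta\})$ is a union of $O(N)$ geodesic segments of length $O(N^2)$. A hyperbolic tetrahedron lies in a uniformly bounded neighbourhood of its edges. So by Lemma~4 there are points $y_1,\dots,y_m\in\HH^3$ and a number $b$, with $m,b\le\poly$, that have the following property. If $z$ lies in a simplex of $\tilde T$ with a vertex in $hT_0$, then
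$$d(\tilde f(z),hgy_i)<\rho/4\quad\text{for some $i$ and some $g$ with $\|g\|\le b$.}$$
We say that every such pair $(hg,i)$ is \emph{assigned} to $z$. Since $f$ is onto, $M$ is covered by $m$ balls of radius $\rho/4$, which bounds its diameter.

Call a triple $(i,g,j)$ \emph{small} if $d(y_i,gy_j)<\rho$. We claim that there is a set $\mathcal R$ of small triples such that
\begin{enumerate}
\item[(a)] $\|g\|\le\poly$ for all $(i,g,j)\in\mathcal R$;
\item[(b)] $\mathcal R$ contains all small triples with $\|g\|\le2b+10$;
\item[(c)] if $(i,g,j),(j,h,k)\in\mathcal R$, then $(j,g^{-1},i)\in\mathcal R$, and $(i,gh,k)\in\mathcal R$ provided that this triple is small.
\end{enumerate}
By the Margulis lemma, the elements that move $y_i$ by less than $2\rho$ generate a cyclic group $\langle\gamma_i\rangle$. If $(i,g,j)$ and $(i,g',j)$ are small, then $g'g^{-1}=\gamma_i^n$ with $|n|\le2/\varepsilon=2^{O(N)}$.

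We grow a program in which, for some of the pairs $(i,j)$, two elements $g_{ij}$ and $\delta_{ij}$ are computed. Here $(i,g_{ij},j)$ is small, and $\delta_{ij}$ is a power of $\gamma_i$ with exponent at most $2/\varepsilon$ in absolute value. At each stage $\mathcal R$ consists of the small triples $(i,g,j)$ with $g\in\langle\delta_{ij}\rangle g_{ij}$. Any such $g$ can be computed with $O(N)$ further lines. Initially $\mathcal R$ is empty.

If (b) or (c) fails, compute the element $g$ of a missing triple $(i,g,j)$. This takes $O(b+N)$ lines. If $g_{ij}$ is not yet defined, put $g_{ij}=g$ and $\delta_{ij}=1$. Otherwise replace $\delta_{ij}$ by a generator of $\langle\delta_{ij},gg_{ij}^{-1}\rangle$, which takes $O(N)$ lines by B\'ezout's identity. Once the exponent of $\delta_{ij}$ is nonzero, each update replaces it by a proper divisor. So there are $O(m^2N)$ steps in all, and the claim follows.

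For each $(g,i)\in\Gamma\times\{1,\dots,m\}$ take a separate copy of the open ball of radius $\rho/2$ about $gy_i$. Glue the balls $(g,i)$ and $(h,j)$ along their whole intersection whenever $(i,g^{-1}h,j)\in\mathcal R$. By (b) and (c) this is an equivalence relation. Two balls are glued either along their whole intersection or not at all, so the resulting manifold $\tilde F$ is Hausdorff. It has an equivariant local isometry to $\HH^3$, and $F=\tilde F/\Gamma$ has a local isometry to~$M$.

Send $z\in\tilde T$ to the point $\tilde f(z)$ in a ball assigned to $z$. If $z$ and $z'$ lie in a common simplex and $d(\tilde f(z),\tilde f(z'))<\rho/2$, then any balls assigned to them are glued, by (b). So this map is well defined, continuous and equivariant. Thus $f$ factors through a component $F_0$ of $F$. Since $f$ has degree one, $H_3(F_0)\ne0$, so $F_0$ is closed. Then $F_0\to M$ is a covering, and it has degree one. Hence the preimage of $F_0$ in $\tilde F$ maps bijectively to $\HH^3$. In particular, any two assigned balls that meet in $\HH^3$ are glued.

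Now let $g\in\Gamma$. Divide $[o,go]$ into $n=O(1+d(o,go))$ segments of length at most $\rho/2$. Each division point is the image of a point of $\tilde T$, and so lies within $\rho/4$ of the centre of an assigned ball $(g_a,i_a)$, where $0\le a\le n$. We can take $\|g_0\|\le b$ and $(g_n,i_n)=(gg_0,i_0)$. Consecutive balls meet, so $\|g_a^{-1}g_{a+1}\|\le\poly$ by (a). It remains to write
$$g=g_0\,(g_0^{-1}g_1)\cdots(g_{n-1}^{-1}g_n)\,g_0^{-1}.\qedhere$$
\end{proof}

Lemma~5 expresses the elements of small displacement in terms of $S$. We also need the converse.

\begin{lemma}
There is a program of size $\poly$ that computes all elements of $S$ and whose letters are elements $g\in\Gamma$ with $d(o,go)\le\poly$.
\end{lemma}
\begin{proof}
We say that a word $a_1\cdots a_n$ in elements of $\Gamma$ \emph{traces} an oriented geodesic segment \emph{with error $E$} if the following holds. There are $g\in\Gamma$ and points $x_0,\dots,x_n$, running in order from the start of the segment to its end in steps of length at most $1$, such that $d(ga_1\cdots a_io,x_i)\le E$ for all $i$. Each letter then moves $o$ by at most $2E+1$. The same word traces every $\Gamma$-translate of the segment, and the inverse word traces the reversed segment. Any subsegment is traced by a subword with error $E+1$. Words tracing consecutive subsegments can be joined by one additional letter without increasing the error.

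For a cut $c$, let $B(c,j)$ be the set of points of its interval within distance $r_j$ of $c$. By induction on $j$ we construct a program containing, for each $c$, a word that traces $x(B(c,j))$ with error $\diam M+2j$. For $j=1$, words of length $O(\theta)$ suffice.

For the inductive step, divide $B(c,j+1)$ into at most eight segments of length at most $r_j/2$, and let $\sigma$ be one of them. Follow the itinerary of Lemma~3 for a point of $\sigma$ until the image of $\sigma$ first meets $\{\cl<\theta\}$. Up to that moment every move applies to the whole image, and the position of each point changes by at most $\eta$ in total. Since $r_j/2+\theta\le r_j$, the last image lies in some $B(c',j)$. So $x(\sigma)$ is traced, with error increased by at most $2$, by a subword of the word for $B(c',j)$ or of its inverse. Join the words so obtained.

Each step uses $O(\kappa)$ subwords and increases the depth $h$ by $O(\log h)$. Therefore, after $J$ steps, we have a program of size $\poly$ that traces the image of every edge, with error $E\le\poly$. For $s\in S$, the vertices $\tilde v_0$ and $s\tilde v_0$ are joined by a path of $O(N)$ edges. Joining the words for these edges and adding one letter at each end, we obtain a word equal to $s$ in which every letter moves $o$ by at most $2E+1$.
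\end{proof}

\begin{theorem}
Let $(T,t)$ and $(T',t')$ be marked triangulations with at most $N$ tetrahedra, with groups $G\supset\Gamma$ and $G'\supset\Gamma'$. Let $\alpha\colon G\to G'$ be an isomorphism with $\alpha(\Gamma)=\Gamma'$. After composing $\alpha$ with an inner automorphism, the images of the standard generators under $\alpha$ and under $\alpha^{-1}$ are computed by programs of size $\poly$ over the standard generators of $G'$ and of $G$, respectively.
\end{theorem}
\begin{proof}
By the Mostow rigidity theorem we may assume that $G=G'$, $\Gamma=\Gamma'$, and $\alpha$ is the identity. Let $o$ and $o'$ be the base points associated with the two triangulations. Translating the lift of the maximal tree of $T'$ by an element of $\Gamma$ conjugates the standard generators of $G'$, and in this way we arrange that $d(o,o')\le\diam M\le\poly$.

By Lemma~6 and the equality $t'o'=o'$, the standard generators of $G'$ are computed by a program of size $\poly$ whose letters move $o'$, and hence $o$, by at most $\poly$. Write each such letter as $\gamma t^i$ with $\gamma\in\Gamma$ and $0\le i<7$. Since $to=o$, Lemma~5 gives $\|\gamma\|\le\poly$. Substituting programs for these elements, we obtain the required program over $S\cup\{t\}$. The other direction is symmetric.
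\end{proof}

In the following theorem, hyperbolicity is a promise about the input: no geometric data are given. Two links are \emph{equivalent} if a homeomorphism of $S^3$ takes one to the other.

\begin{theorem}
Each of the following problems belongs to $\mathrm{PSPACE}$ and, under the generalized Riemann hypothesis, to $\Sigma_2^p$.
\begin{enumerate}
\item Decide whether two triangulated closed orientable hyperbolic $3$-manifolds are homeomorphic.
\item Decide whether two compact orientable hyperbolic $3$-manifolds with nonempty totally geodesic boundary, given by ordinary or ideal triangulations, are homeomorphic.
\item Decide whether two hyperbolic links, given by diagrams, are equivalent.
\end{enumerate}
\end{theorem}
\begin{proof}
We first convert each input, in polynomial time, into a marked triangulation. Two barycentric subdivisions make a triangulation simplicial. In case (1) we take $t=1$. In case (2) we truncate and subdivide the tetrahedra if they are ideal, take the double, and let $t$ be its reflection. In case (3) we triangulate $S^3$ with the link in the $1$-skeleton \cite{HLP99} and guess an orientation of the link. We take the $7$-fold cyclic branched covering that sends every oriented meridian to $1\in\mathbb Z_7$, and let $t$ generate the deck group. By the orbifold theorem \cite{BP01}, this covering has a hyperbolic metric in which $t$ is an isometry.

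In each case the input is recovered from the orbifold $\HH^3/G$. So, by Mostow rigidity, the answer is positive if $G\cong G'$. Conversely, if the answer is positive, then there is an isomorphism $G\to G'$ taking $\Gamma$ to $\Gamma'$ (for suitable orientations in case (3)).

Let $X$ and $X'$ be the sets of standard generators. We guess programs, of the polynomial size provided by Theorem~1, that assign a word $\alpha(x)$ over $X'$ to each $x\in X$ and a word $\beta(x')$ over $X$ to each $x'\in X'$. They define mutually inverse isomorphisms if and only if the words
$$\beta(r')\quad\text{and}\quad\beta(\alpha(x))\,x^{-1}$$
are trivial in $G$ for all relators $r'$ of $G'$ and all $x\in X$, and the symmetric condition holds in $G'$. All these words are computed by programs of polynomial size. By Theorem~1, some guess passes this test exactly when the answer is positive.

Since $G\subset O(3,1)$, a word is trivial in $G$ if and only if every representation $G\to GL_4(\mathbb C)$ sends it to the identity. Introduce unknown $4\times4$ matrices for each generator, for each line of the program, and for their inverses. We include the relators of $G$ and their prefixes among the lines. Impose the quadratic equations that define the lines and the inverses, and require the relators to be the identity. Let $A_1,\dots,A_k$ be the matrices of the words to be tested, and add the equation
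$$\sum_{l,i,j}y_{lij}\,(A_l-\mathrm{Id})_{ij}=1$$
in new unknowns $y_{lij}$. This system has integer coefficients and polynomial size. It has no complex solution if and only if all the tested words are trivial in $G$. We form the analogous system for~$G'$.

Solvability of such a system is decidable in polynomial space \cite{Can88}, so we can run through all guesses in polynomial space. Under the generalized Riemann hypothesis solvability belongs to $\mathrm{AM}\subset\Pi_2^p$ \cite{Koi96}. Then unsolvability of both systems is a $\Sigma_2^p$ condition, and it remains one after the initial existential guess.
\end{proof}

\end{document}
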